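# $E_1$ is the only obstruction to classification by orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $E_1$ conjecture: a Borel equivalence relation is Borel reducible to the orbit equivalence relation of a Polish group action if and only if $E_1$ is not Borel reducible to it. The action can always be taken to be free.

## 1. Introduction

Shani [Sh2] gives ergodicity criteria that rule out classification by sets of reals, sets of sets of reals, and so on. The basic question about an obstruction is whether it is the only one. For real invariants, the answer is the Glimm–Effros dichotomy [HKL]. Classification at any level of the Friedman–Stanley hierarchy is a special case of classification by the orbits of a Polish group action. We identify the exact obstruction to this more general kind of classification.

Let $E_1$ be eventual equality on $(2^\omega)^\omega$. Kechris and Louveau [KL] proved that $E_1$ is not Borel reducible to the orbit relation of a Borel action of a Polish group, nor to an idealistic Borel equivalence relation. The converse, for Borel relations, is the $E_1$ conjecture [KL, HK]. It was known for:

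- hypersmooth relations [KL];
- relations given by Borel ideals on $\omega$ [So1];
- coset relations of abelian Borel subgroups and of increasing unions of Polishable subgroups [So2];
- relations below $E_1\times E_3$ [Kan];
- treeable relations whose treeing satisfies an additional topological assumption [CLM];
- countable unions of smooth subrelations and, in the idealistic form, of subrelations reducible to strongly ccc-idealistic potentially $F_\sigma$ relations [dRM].

We prove it in general.

**Theorem A.** *For a Borel equivalence relation $E$ on a Polish space, the following are equivalent.*

1. $E_1\not\le_B E$.
2. *$E$ is Borel reducible to the orbit relation of a Borel action of a Polish group.*
3. *$E$ is Borel reducible to the orbit relation of a free Borel action of a Polish group.*
4. *$E$ is Borel reducible to an idealistic Borel equivalence relation.*

The orbit relation of a free Borel action is Borel and idealistic, so (3) implies (2) and (4). Each of these implies (1) by [KL]. The new implication is (1)$\Rightarrow$(3).

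Since $E_1$ has no absolute complete classification [Sh1], it follows that every Borel relation with an absolute complete classification in the sense of [Sh2], by invariants of any kind, is classifiable by orbits.

The first step is of independent interest. In the terminology of [Cl], it implies that $E_1$ is prime.

**Theorem B.** *Let $E\supseteq E_1$ be a Borel equivalence relation on $(2^\omega)^\omega$. Either $E_1\le_B E$, or some $E$-class contains a product $\prod_n P_n$ of Cantor sets.*

Section 3 proves Theorem B using a game in the style of Kastanas [Kas]. Section 4 applies it twice to combine countably many ways of moving inside a class into one. Section 5 solves the problem on a comeager set, refining topologies as Solecki [So2] does for subgroups. Section 6 removes the exceptional meager set using the Gandy–Harrington topology, as in [HKL].

## 2. Preliminaries

We use standard results from [Ke, Gao]. *Selection* means Jankov–von Neumann uniformization, followed by restriction to a dense $G_\delta$ on which the selector is continuous. *Reflection* means that a $\Sigma^1_1$ set with a property that is $\Pi^1_1$ on $\Sigma^1_1$ has a $\Delta^1_1$ superset with that property. We also use its boldface version.

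A *cube* is a countable product of Cantor sets, and a *subcube* is a product of Cantor subsets of its factors. A comeager subset of a cube contains a subcube. Hence a Borel map on a cube is continuous on a subcube.

Enumerate $\omega^2$ as $(m_j,k_j)_{j\in\omega}$ with $m_j\le j$. For $z\in(2^\omega)^\omega$, let $z|j=(z_{m_i}(k_i))_{i<j}$. For $a,a'\in2^j$, write $a\sim_m a'$ if $a(i)=a'(i)$ whenever $m_i\ge m$.

Juxtaposition denotes composition of relations. Thus
$$BB^{-1}=\{(y,y'):\exists u\ (y,u),(y',u)\in B\}.$$
An *$R$-clique* is a set $A$ with $A^2\subseteq R$. The diagonal is $\Delta$.

A *cocycle* is a Borel map $c$ from $E$ to a Polish group $\Gamma$ with $c(x,y)c(y,z)=c(x,z)$. We identify $(x,y)\in E$ with the triple $(x,y,c(x,y))$. The induced topology on $E$ is the *$c$-topology*.

A *pseudometric on $E$* is a map $E\to[0,1]$ that is a pseudometric on each class. It is a *gauge* if it is Borel and every class is separable. In the next three lemmas, $E$ is any Borel equivalence relation.

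**Lemma 2.1.** *Suppose that $R\subseteq E$ is symmetric and coanalytic, and that each class is a countable union of $R$-cliques in $\sigma(\boldsymbol\Sigma^1_1)$. Then $E$ is a countable union of Borel sets $B$ with $BB^{-1}\subseteq R$.*

*Proof.* Join $(y,u),(y',u)\in E$ when $(y,y')\notin R$. If this analytic graph has no countable Borel colouring, it receives a continuous homomorphism from $G_0$ [KST]. The coordinate $u$ is constant along this homomorphism, because $G_0$ has a dense component. The cliques then pull back to a countable Baire measurable colouring of $G_0$, which is impossible. ∎

**Lemma 2.2.**

(a) *Let $d$ be a pseudometric on $E$ with every set $\{d<r\}$ analytic, and let $0\le\ell\le d$ be Borel. There is a Borel pseudometric $\rho$ with $\ell\le\rho\le d$.*

(b) *Let $R_n$ be symmetric Borel relations with $R_0=E$ and $R_{n+1}^3\subseteq R_n$. Suppose that, for every $n$, each class is a countable union of $R_n$-cliques. There is a gauge $\rho$ with $\{\rho<2^{-n}\}\subseteq R_n$.*

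*Proof.* (a) Regard $\{(x,y,r)\in E\times\mathbb Q_{>0}:d(x,y)<r\}$ as a set of weighted links. Every chain of links from $x$ to $y$ has weight at least $\ell(x,y)$. By reflection there is a Borel function $f_0\le d$ whose chain pseudometric $d_1$ still dominates $\ell$. Repeating gives $d\ge f_0\ge d_1\ge f_1\ge\cdots\ge\ell$. Take the limit.

(b) Let $\delta(x,y)=\inf\{2^{-n}:xR_ny\}$. By the usual metrization lemma, its chain pseudometric $d$ satisfies $\delta/2\le d\le\delta$. Apply (a) with $\ell=\delta/2$. ∎

Let $\mathbb U$ be the Urysohn space.

**Lemma 2.3.** *Let $\rho$ be a gauge on $E$. Suppose that $X$ is a Borel set and $g_n$ are Borel maps on $X$ such that $(g_n(x))_n$ is dense in $([x]_E,\rho)$. There are a cocycle $c:E|X\to\operatorname{Iso}(\mathbb U)$ and a Borel map $\iota:X\to\mathbb U$ with*
$$\rho(x,y)=d_{\mathbb U}(\iota x,\,c(x,y)\iota y).\tag{1}$$

*Proof.* For a class $C$, let $C^*$ be the completed Katětov tower over $(C,\rho)$. It is isometric to $\mathbb U$. The sequence $(g_n(x))$ provides a dense sequence in $[x]^*$, and back-and-forth provides an isometry $j_x:[x]^*\to\mathbb U$. Both constructions are Borel in the distances [GK, Chapter 2]. Put $c(x,y)=j_xj_y^{-1}$ and $\iota x=j_x(x)$. ∎

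## 3. Proof of Theorem B

In this section Cantor sets are subsets of $2^\omega$, and $P<Q$ refers to the lexicographic order. The factors of a cube are its *columns*. We need a known form of the Hales–Jewett theorem (see [Kar]), and include a proof.

**Lemma 3.1.** *Let $A_0\subseteq A_1\subseteq\cdots$ be finite alphabets, and finitely colour the words over their union. There are a nonempty word $w_0$ and variable words $w_n(v)$, $n\ge1$, each beginning with $v$, such that all the words $w_0w_1(a_1)\cdots w_n(a_n)$ with $n\ge0$ and $a_i\in A_i$ have the same colour.*

*Proof.* Let $p$ be a minimal idempotent ultrafilter on the constant words. The ultrafilters concentrating on words beginning with $v$ form a right ideal, so one of them is an idempotent $q$ with $qp=q$. Let $q_a$ be its image under substitution of $a$. Then $pq_a$ is an idempotent below $p$. Hence $pq_a=p$ and $q_aq_b=q_apq_b=q_a$.

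Let $C\in p$ be a colour class. These identities let us choose $w_0$ from a set in $p$, and each later $w_n$ from a set in $q$, so that each of the finitely many words $u=w_0\cdots w_n(a_n)$ satisfies $u\in C$ and $u^{-1}C\in q_b$ for all $b\in A_{n+1}$. ∎

A *cut* of a cube $\prod_{i\in\omega}P_i$ consists of two Cantor sets $P^-<P^+$ inside $P_0$, together with Cantor subsets of the other columns. Cuts are refined by shrinking their sets. A set of cuts is *rich* if it is closed under refinement and contains a cut of every subcube.

**Lemma 3.2.** *Any two rich sets meet.*

*Proof.* Given a rich set $\mathcal D$, it suffices to find a subcube every cut of which has a refinement in $\mathcal D$.

We build a Cantor scheme in each column. Before round $k$, column $i$ has pieces indexed by bits $(a_l(i))_{i\le l<k}$. Thus a word $a=(a_l)_{l<k}$ with $a_l\in2^{l+1}$ selects one piece in each column. In round $k$:

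- Split every piece of column $0$ into a left and a right Cantor set. Now each $a$ determines a cut.
- For each $a$ in turn, if its cut has a refinement in $\mathcal D$, shrink the pieces to that refinement and call $a$ *good*. Otherwise call $a$ *bad*.
- Split every piece of columns $1,\dots,k$ in two. Make all pieces in columns $0,\dots,k$ have diameter at most $2^{-k}$.

Infinite words parametrize the limit cube. Apply Lemma 3.1 with $A_n$ the set of binary sequences supported on $\{0,\dots,n\}$, truncating the letter at position $l$ to its first $l+1$ bits.

The infinite words $w_0w_1(a_1)w_2(a_2)\cdots$ form a subcube, since column $i$ depends continuously and injectively on $(a_n(i))_{n\ge\max(1,i)}$. Two points of its column $0$ first differ at the start of some $w_n$. Therefore each cut of this subcube has a common refinement with the cut of some word $w_0\cdots w_{n-1}(a_{n-1})$. By richness these words are not all bad, so they are all good. ∎

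**The game.** A *position of index $n$* is a pair of cubes $(P,Q)$ with $P_i\cap Q_i=\emptyset$ for $i<n$ and $P_i=Q_i$ for $i\ge n$. Column $i$ has *sign* $0$ if $P_i<Q_i$, and sign $1$ if $Q_i<P_i$.

In round $n$, player II moves first. She plays a position of index $n+1$ and a binary string $t$ of length greater than $n$, such that column $n$ has sign $t(n)$. Player I then plays a position of index $n+1$ whose columns $0,\dots,n$ have diameter at most $2^{-n}$, together with a binary string. Each position must refine the preceding one, and each string must extend the preceding one.

The positions shrink to a pair $(x,y)$, and II wins if $xEy$. The game is determined, by Borel determinacy for arbitrary sets of moves [Ke, 20.5].

**Case 1: I has a winning strategy.** We construct $g\in2^\omega$, a partition of $\omega$ into finite intervals $I_0=\{0\}<I_1<\cdots$, and cubes $V_a$ for $a\in2^{<\omega}$. Write $g^\epsilon(i)=g(i)+\epsilon(m)\bmod2$ for $i\in I_m$.

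At stage $j$, finitely many intervals, including $I_0,\dots,I_j$, have been defined, and $g$ is defined on their union. For $a,a'\in2^j$ and $i\in I_m$, the $i$th columns of $V_a$ and $V_{a'}$ are equal if $a\sim_ma'$, and disjoint otherwise. In the remaining columns all the cubes agree. Equal columns are always shrunk together.

To pass to stage $j+1$, begin with $V_{a^\frown b}=V_a$. Treat $i=0,\dots,\max I_{m_j}$ in order. Split each set in column $i$ into a left and a right Cantor set, giving $a^\frown b$ the left one exactly when $g(i)+b=0\bmod 2$. An ordered pair of nodes *moves* if this separates its previously equal $i$th columns. Its cubes then form a position of index $i+1$.

After splitting column $i$, open a new nonempty interval $I_M$. Consider in turn every moving pair and every $\epsilon\in2^{M+1}$ for which $g^\epsilon$ gives the actual signs of that pair in columns $0,\dots,i$. Let II play the current position and the current finite string $g^\epsilon$. If $i=0$, this starts a new run. Otherwise it continues the run made for the ancestors of the pair, and the corresponding initial segment of $\epsilon$, when they moved at column $i-1$. Shrink the columns to I's reply. Extend $I_M$ and $g$ so that $g^\epsilon$ becomes I's string.

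Also make the diameters tend to zero, and let $\phi(z)$ be the point of $\bigcap_jV_{z|j}$. For $i\in I_m$, the coordinate $\phi(z)_i$ depends only on $(z_l)_{l\ge m}$. Thus $zE_1z'$ implies $\phi(z)E\phi(z')$.

If $z,z'$ are not $E_1$-related, their nodes move at every column, in increasing order. All columns of one interval are separated by the same bit, so their signs form a sequence $g^\epsilon$. The associated runs combine into a play following I's strategy, with outcome $(\phi(z),\phi(z'))$. So $\phi$ is a continuous reduction of $E_1$ to $E$.

**Case 2: II has a winning strategy.** We join one point to every point of a cube by a path of length four. Each separation that II imposes on one edge will be cancelled on another. The vertices are $0,\dots,4$, and the oriented edges are
$$e_1=(0,1),\quad e_2=(2,1),\quad e_3=(2,3),\quad e_4=(4,3).$$

At stage $n\ge1$ we have the following data.

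- Each column $i<n$ has finitely many disjoint Cantor sets, called *pieces*. A *history* $h$ chooses one piece in each such column.
- Each $h$ has cubes $V_h^0,\dots,V_h^4$. The cube $V_h^0$ does not depend on $h$, and the first $n$ columns of $V_h^4$ are given by $h$. For $i\ge n$, all cubes share a common $i$th column.
- Each edge of each history has a run following II's strategy and ending with her move in round $n-1$. The cubes at the endpoints of the edge refine that move.
- Each history has a *plan*. It consists of four strings $t_1,\dots,t_4$ of equal length, extending the last strings of the four runs. Each $i$ in their domain has one of two types:
$$\text{A: } t_1(i)=t_2(i),\ t_3(i)=t_4(i);\qquad \text{B: } t_2(i)=t_3(i),\ t_1(i)=t_4(i).$$

To start, use II's first move $((P,Q),t)$ on all four edges. Put $P$ at the even vertices and $Q$ at the odd vertices.

Regard the pieces, the common columns and the remaining columns as countably many *variables*, which can be shrunk independently. Lengthen the plans to include column $n$, and treat the histories in turn.

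If $n$ has type A for $h$, *detach* vertex $1$ and then vertex $3$. Otherwise detach vertex $2$, and then vertices $1$ and $3$ together. To detach vertices means to cut the common set in column $n$ into $P^-<P^+$, give one half to those vertices of $h$ as a new variable, and keep the other half as the common set. Each detachment newly separates exactly two edges $e,e'$. They have the same planned sign, and we allocate the halves to realize it.

We choose the cut in the cube of all variables, with the common set in column $n$ distinguished. Let $\mathcal D_e$ consist of the cuts whose resulting position on $e$ refines II's reply to some legal move of I that uses the planned string. This set is rich: given a subcube, let I play inside it and use II's reply. Lemma 3.2 gives a cut in $\mathcal D_e\cap\mathcal D_{e'}$. Use it, and extend the two runs.

The two replies may lengthen the strings differently. Pad them to equal length. The edges $e,e'$ are paired in one type, so they belong to different pairs in the other type. Copying their new digits to their partners in the other type therefore extends the plan.

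When all histories have been treated, every $V_h^4$ still has the common set in column $n$. Make this the single piece of that column. Then split every piece in two. Each new history inherits the runs, the plan and copies of the three middle cubes from its parent.

The pieces converge to Cantor sets $P_i$. Every $z\in\prod_iP_i$ determines four plays won by II, which join $z$ to the single limit point of the cubes $V^0$. Hence $\prod_iP_i$ lies in one class. ∎

## 4. Combining countably many directions

From now on, **$E$ is Borel and $E_1\not\le_BE$.** In this section $E$ lives on a Polish space $Y$ and $c$ is a cocycle. Let $\mathcal W$ be $E$ with a Polish topology finer than the $c$-topology.

A symmetric $c$-closed relation $S\subseteq E$ is *big on* an open set $U$ if, for some comeager $Y'$, every set $[y]_E\cap U\cap Y'$ is a countable union of $S$-cliques. It is *big* if it is big on $Y$, and *nowhere big* if it is big on no nonempty open set.

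A *direction* is a map $f$ from a nonempty Polish space $D$ into one class, such that $(d,d')\mapsto(f(d),f(d'))$ is continuous for the $c$-topology.

**Proposition 4.1.** *Let $S_i$, $i\in\omega$, be reflexive, symmetric, $c$-closed and nowhere big. There is a direction $f:D\to Y$ such that no nonempty open subset of $D$ is mapped into an $S_i$-clique, for any $i$.*

### Families and arrows

A *family* $p$ consists of a nonempty Polish space $T$, a cube $Z=\prod_{j\in J}Z_j$, and continuous maps $y:T\to Y$ and $\phi:T\times Z\to Y$. We allow $J=\emptyset$. We require that $\phi(t,z)\,E\,y(t)$ and that $y$ be *category preserving*, meaning that preimages of meager sets are meager. Put
$$w_p(t,z)=(\phi(t,z),y(t))\in\mathcal W.$$

An *arrow* $\theta:p'\to p$, where $J\subseteq J'$, is a continuous map of the form
$$\theta(t,z,v)=\bigl(\theta_T(t,v),(\theta_j(t,v,z_j))_{j\in J}\bigr).$$
Here $z$ lists the coordinates in $J$, and $v$ lists those in $J'\setminus J$. We require:

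1. $\phi'=\phi\circ\theta$;
2. each $\theta_j$ is injective in $z_j$;
3. for every dense open $O\subseteq T$, the open set $\{t:\forall v\ \theta_T(t,v)\in O\}$ is dense in $T'$.

Arrows compose. A *box* is the product of a nonempty open subset of $T$ and a nonempty clopen subcube. Boxes are families, and their inclusions are arrows. If an arrow maps one box into another, its restriction is an arrow.

A set of arrows into $p$ is *dense* if it is closed under precomposition and every arrow into $p$ has a precomposition in it.

**Lemma 4.2.** *Let $\mathcal D_k$, $k\in\omega$, be dense sets of arrows into $p$. There is an arrow $\theta:q\to p$ such that $w_q$ is continuous and, for each $k$, every point of $q$ has a box neighbourhood on which $\theta$ belongs to $\mathcal D_k$.*

*Proof.* A *grid* partitions finitely many factors of a cube into finitely many clopen cells.

Suppose that an arrow $p'\to p$, a grid on $Z'$, and $k$ are given. For one subcube $b$ of the grid, choose an arrow into $T'\times b$ whose composite lies in $\mathcal D_k$. For $j\in J'$, identify the $j$th factor of its source with $b_j$, and extend its $j$th coordinate map by the identity outside $b_j$. Defining the new $\phi$ by composition gives an arrow into $p'$ that maps each cell into itself. Repeat for the other subcubes. We obtain a cell-preserving arrow $p''\to p'$ whose composite lies in $\mathcal D_k$ over every subcube of the grid.

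We now build families $p_s$ for $s\in\omega^{<\omega}$, with $p_\emptyset=p$, and fix complete metrics on them. Adding dummy factors, we arrange that the cube of $p_s$ depends only on $k=|s|$. Call its index set $J_k$, and make these sets strictly increasing.

Given $p_s$, choose a base $(T_{s,i})_i$ of nonempty open subsets of $T_s$. For each $i$ choose a grid refining the preceding grid on the branch. By compactness, these choices can be made so that, for each subcube $b$ of the grid, the image of $T_{s,i}\times b$ in every $p_r$, $r\subseteq s$, has diameter at most $2^{-k}$. Apply the preceding paragraph to $T_{s,i}\times Z_s$, this grid and $\mathcal D_k$, obtaining $p_{s^\frown i}$.

Let $Z_\infty$ be the cube indexed by $\bigcup_kJ_k$. For $\alpha\in\omega^\omega$ and $z\in Z_\infty$, let $b_m(z)$ be the subcube containing $z|J_m$ in the $m$th grid along $\alpha$. The images of
$$T_{\alpha|m,\alpha(m)}\times b_m(z)\qquad(m\ge k)$$
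in $p_{\alpha|k}$ are nested. They converge to a point $\Theta_k(\alpha,z)$. The maps $\Theta_k$ are continuous and commute with the arrows of the tree.

On each set $[s]\times Z_\infty$ with $|s|=k$, the map $\Theta_k$ has the coordinate form of an arrow, being a limit of such maps. It satisfies condition 2. Indeed, if $z,z'$ differ only at $j\in J_k$, then for large $m$ their $\Theta_m$-images differ exactly at $j$, and arrows preserve this. It also satisfies condition 3. Given a dense open $O\subseteq T_s$ and $s'\supseteq s$, choose $T_{s',i}$ inside the dense open set supplied by condition 3 for $p_{s'}\to p_s$.

For fixed $\alpha$, the map $z\mapsto\phi\Theta_0(\alpha,z)$ sends points differing in finitely many coordinates to $E$-related points. By Theorem B it maps a subcube into one class. Choose a point $z_\alpha$ of this subcube, and let $y_q(\alpha)$ be the value of $y$ at the $T$-coordinate of $\Theta_0(\alpha,z_\alpha)$. After thinning, there is a coordinatewise embedding $e_\alpha:Z_\infty\to Z_\infty$ for which
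$$w_\alpha(z)=\bigl(\phi\Theta_0(\alpha,e_\alpha z),y_q(\alpha)\bigr)$$
is a continuous map into $\mathcal W$.

The condition on $(\alpha,z_\alpha,e_\alpha,w_\alpha)$ is Borel. By selection, make these choices continuous on a dense $G_\delta$ set $T_q\subseteq\omega^\omega$. Condition 3 shows that $y_q$ is category preserving. Put $\theta(\alpha,z)=\Theta_0(\alpha,e_\alpha z)$ and $\phi_q=\phi\circ\theta$. On any box where $\alpha|(k+1)$ and $b_k(e_\alpha z)$ are constant, $\theta$ factors through a member of $\mathcal D_k$. ∎

**Lemma 4.3.** *For every family $p$ and every $i$, there is an arrow $\theta:p'\to p$ with one new coordinate $v$ such that*
$$\bigl(y\theta_T(t,v),\,y\theta_T(t,v')\bigr)\notin S_i\quad\text{whenever }v\ne v'.$$

We call this an *$i$-attachment*.

*Proof.* Consider the continuous maps $h:2^\omega\to T$ such that $v\mapsto(yh(0),yh(v))$ is continuous into $\mathcal W$, and distinct $v$ give $S_i$-unrelated points $yh(v)$. They form an analytic set $H$. Indeed, given the map into $\mathcal W$, the last condition is $G_\delta$.

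Every dense $G_\delta$ set $T_0\subseteq T$ contains the range of a member of $H$. To see this, note that $y(T_0)$ is comeager in some nonempty open set. Since $S_i$ is not big there, the open graph dichotomy for analytic sets [Fe] gives a Cantor set of pairwise unrelated points of $y(T_0)$ within one class. Lift it to $T_0$ by selection, and thin it.

Parametrize $H$ continuously as $(h_t)_{t\in\omega^\omega}$. Delete every basic open set of parameters for which some comeager subset of $T$ contains none of the corresponding ranges. The remaining closed set $T'$ is nonempty. Each nonempty open subset of $T'$ has a range inside any prescribed comeager set.

Put $\theta(t,z,v)=(h_t(v),z)$ and $y'(t)=yh_t(0)$. The preceding sentence gives condition 3 and category preservation. ∎

*Proof of Proposition 4.1.* Let $\sigma$ range over a countable base of $\mathcal W$ that includes $\mathcal W$. A family $q$

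- *hits* $\sigma$ if $w_q$ is continuous with range in $\sigma$;
- *omits* $\sigma$ if it receives no arrow from a family that hits $\sigma$;
- *favours* $\sigma$ if it receives no arrow from a family that omits $\sigma$.

By Lemma 4.2, no family omits $\mathcal W$.

Start with $T=Y$, $J=\emptyset$ and $y=\phi=\mathrm{id}$. For each $\sigma$, the arrows whose source omits or favours $\sigma$ form a dense set. Lemma 4.2 gives a family $p_1$ which, for each $\sigma$, is covered by boxes that omit or favour $\sigma$.

Let $\mathcal D_{\sigma,i}$ consist of the arrows $r\to p_1$ for which either $r$ omits $\sigma$, or there is a factorization
$$r\to q'\to q\to p_1\tag{2}$$
in which $q$ hits $\sigma$ and $q'\to q$ is an $i$-attachment. These sets are dense. Apply Lemma 4.2 again to obtain $\theta:p_2\to p_1$. Fix $t\in T_2$, and put $x(z)=\phi_2(t,z)$.

Suppose that the restriction of $\theta$ to a box $T_0\times b$, with $t\in T_0$, has a factorization (2). Composing with $w_q$ gives a continuous map $w:b\to\mathcal W$ whose first coordinate is $x(z)$. Call it a *section of type $i$*. Varying only the attachment coordinate of $z$ gives $S_i$-unrelated second coordinates of $w(z)$. Sections exist because $\mathcal W$ is never omitted.

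We claim that if $w$ is a section and $w(z)\in\sigma$, then for every $i$ there is a section $w'$ of type $i$ with $w'(z)\in\sigma$. Take a box $B\ni\theta(t,z)$ that omits or favours $\sigma$. A small box in the family $q$ defining $w$ hits $\sigma$ and maps into $B$. Thus $B$ favours $\sigma$. A small box around $(t,z)$ maps into $B$ and gives a member of $\mathcal D_{\sigma,i}$. It cannot omit $\sigma$, so it provides $w'$.

Let $D$ be the closure in $Z_2\times\mathcal W$ of the union of the graphs of all sections. Define $f(z,(x(z),u))=u$. This is a direction, since
$$c(y_2(t),u)=c(y_2(t),x(z))\,c(x(z),u)$$
is continuous on $D$. By the claim, every nonempty open subset of $D$ meets a section of each type $i$. It therefore contains two points with $S_i$-unrelated images. ∎

## 5. The theorem on a comeager set

**Theorem 5.1.** *Let $E$ live on a Polish space $Y$, and fix countably many countable Borel covers of $E$. There are a dense $G_\delta$ set $Y^*$ and a cocycle $c:E|Y^*\to\Gamma$ such that:*

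(a) *the graph of $c$ is closed in $Y^*\times Y^*\times\Gamma$;*

(b) *for each given cover and each $y\in Y^*$, some member $B$ has the property that $BB^{-1}$ contains a $c$-neighbourhood of $(y,y)$ in $E|Y^*$.*

It suffices to prove this for the pullback of $E$ to $Y\times2^\omega$ and then restrict to a generic section. We may therefore assume that **$\Delta$ is nowhere big**. In this section, cocycles need only be defined over comeager sets.

### Spans

A *span* is a nonempty Polish space $L$ with continuous category-preserving maps $s,t:L\to Y$ such that $s(l)\,E\,t(l)$. We also write $L$ for the relation $(s,t)(L)$. A *portion* is a nonempty open subset.

We use the Kuratowski–Ulam theorem for continuous category-preserving maps: a comeager set is comeager in almost every fibre [MT, Appendix A]. Iterating it $\omega$ times, we can pass to dense $G_\delta$ subsets of $Y$ and of countably many spans with the following properties. The maps $s,t$ take the members of prescribed countable bases onto clopen sets. The given cocycles are continuous on the spans. Each new fibre is dense in the corresponding old fibre. We call this *discarding*, and do it whenever new objects appear.

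After discarding, fibre products of spans are spans when nonempty, and the following hold.

**(F1)** If $y_n\to s(l)$, there are $l_n\to l$ with $s(l_n)=y_n$ for large $n$, and similarly for $t$. In particular, $\overline R L\subseteq\overline{RL}$ and $L\overline R\subseteq\overline{LR}$ in any of the given cocycle topologies.

**(F2)** Each section $(\overline L)_y$ is the closure of $L_y$.

The first follows from openness. The second holds because the set of $y$ for which $L_y$ meets a given basic open subset of $Y\times\Gamma$ is clopen. Further discarding does not change the closure of a span.

A cocycle $c'$ *extends* $c$ if $c=\pi\circ c'$ over a comeager set, for a specified continuous homomorphism $\pi$.

**Lemma 5.2.** *For every cocycle $c$ there are an extension $c'$ and a span $K$, with $s(K)$ dense, such that the following holds after discarding. For each portion $L$ of $K$, there are a nonempty open $V\subseteq s(L)$ and a neighbourhood $\Omega$ of $1$ with*
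$$\{(y,y')\in E\cap V^2:c'(y,y')\in\Omega\}\subseteq\overline{LL^{-1}}.\tag{3}$$
*The closure is taken in the $c$-topology.*

*Proof.* Closure and bigness refer to $c$ throughout.

**Step 1: the span.** Call $B\subseteq E$ *small* if, for some comeager $Y'$, the relation
$$\Delta\cup\overline{(B|Y')(B|Y')^{-1}}$$
is nowhere big. Sets with a meager projection are small.

For nonempty open $U$, the set $E|U$ is not covered by countably many small sets $B_i$. Otherwise, apply Proposition 4.1 to the corresponding relations on a dense $G_\delta$ subset of $U\cap\bigcap_iY_i'$. Fix $u\in f(D)$. Some set $\{d:(f(d),u)\in B_i\}$ is dense in a portion of $D$. By continuity that portion maps into a clique, a contradiction.

Let $K$ be what remains of $\mathcal W$ after deleting all open sets that are countable unions of small sets. No portion of $K$ is small. Thus $K$ is a span and $s(K)$ is dense. Discarding preserves density in fibres, and $\Delta$ is nowhere big. Consequently:

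$$\text{for every portion }L,\ \overline{LL^{-1}}\text{ is big on a nonempty open subset of }s(L).\tag{4}$$

**Step 2: if $F$ is big, every span $M$ has a portion $L$ with $LL^{-1}\subseteq F$.** By the Baire category theorem, each nonempty fibre of $t$ has a portion whose $s$-image is an $F$-clique. A single basic open set $L'\subseteq M$ works for a set of fibres dense in some nonempty open $V\subseteq t(L')$. By (F1), $L=L'\cap t^{-1}V$ is as required.

**Step 3: if $F$ is big, there is a big $S$ with $SS\subseteq F$.** It suffices to find, below any nonempty open $U$, a nonempty open $V$ and a relation $S_V$, big on $V$, with $S_VS_V\subseteq F$. We can then take $\bigcup_V(S_V\cap V^2)$ over a maximal disjoint family.

Apply Step 2 to the composite span $KK$ over $U$. We obtain portions $K_1,K_2$ with
$$s(K_2)\subseteq U,\qquad s(K_1)\subseteq t(K_2),\qquad K_2K_1K_1^{-1}K_2^{-1}\subseteq F.$$
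Put $Q=\overline{K_1K_1^{-1}}$. By (4), we can shrink $K_2$ so that $Q$ is big on $t(K_2)$. By (F1), $K_2QK_2^{-1}\subseteq F$.

For each basic portion $L\subseteq K_2$, define
$$H_L=\{(y,y')\in E:\ (y,y'')\in F\text{ whenever }(y',y'')\in LL^{-1}\}.$$
This relation is reflexive, and it is closed by (F1). By (F2), $H_L\overline{LL^{-1}}\subseteq F$.

We claim that some $H_L\cap H_L^{-1}$ is big on a nonempty open subset of $s(L)$. Otherwise, apply Proposition 4.1 on $s(K_2)$ to the nowhere big relations
$$\Delta\cup\bigl(H_L\cap H_L^{-1}\cap s(L)^2\bigr),$$
obtaining $f:D\to s(K_2)$. On the Polish space $\{(d,l)\in D\times K_2:f(d)=s(l)\}$, the map $(d,l)\mapsto t(l)$ is a direction. Since $Q$ is big on $t(K_2)$, some portion maps into a $Q$-clique. We may take this portion to be defined by $d\in D'$ and $l\in L$, where $L$ is basic and $f(D')\subseteq s(L)$.

Let $y,y'\in f(D')$ and $(y',u),(y'',u)\in L$. Choose $(y,\tilde u)\in L$. Then $\tilde uQu$, so $(y,y'')\in K_2QK_2^{-1}\subseteq F$. Hence $f(D')$ is an $H_L$-clique, a contradiction.

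Given the claim, (4) provides a smaller open set $V$ on which $S_V=H_L\cap H_L^{-1}\cap\overline{LL^{-1}}$ is big. This relation satisfies $S_VS_V\subseteq F$.

**Step 4: the cocycle.** Enumerate the basic portions as $L_n$, and choose $V_n\subseteq s(L_n)$ by (4). The relations
$$F_n=\overline{L_nL_n^{-1}}\cup(E\setminus V_n^2)$$
are big. By Step 3, choose big $R_n$ with $R_0=E$ and $R_{n+1}^3\subseteq R_n\cap F_n$. After discarding, Lemma 2.2 gives a gauge $\rho$ such that each $F_n$ contains some $\{\rho<\epsilon\}$.

Apply Lemma 2.1 to the relations $\{\rho\le2^{-n}\}$, and select a point in each nonempty section of each resulting Borel set. This gives dense sequences in the classes, as Borel functions on a comeager set. Lemma 2.3 now gives $c^+$ and $\iota$. Discard to make $\iota$ continuous. By (1), the cocycle $c'=(c,c^+)$ satisfies (3). ∎

### Thin sets

Let $\mathcal G_c\subseteq Y^2\times\Gamma$ consist of the points whose every neighbourhood meets $E|Y'$ for every comeager $Y'$. We form this closed set in the original space $Y$.

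Delete from $\mathcal W$ all basic open sets missing some such $E|Y'$. What remains is a span $G_c$ with closure $\mathcal G_c$. After discarding, $E$ is therefore a dense subset of $\mathcal G_c$. The first projection $\mathcal G_c\to Y$ is category preserving.

An extension $c'$ induces a continuous map $\mathcal G_{c'}\to\mathcal G_c$. Call a closed set $F\subseteq\mathcal G_c$ *thin* if its preimage is nowhere dense for every extension $c'$. Preimages and finite unions of thin sets are thin. For $B\subseteq Y^2$, write $\widetilde B=\mathcal G_c\cap(B\times\Gamma)$.

**Lemma 5.3.** *For each Borel $B\subseteq Y^2$, there are a cocycle $c$ and an open $O\subseteq\mathcal G_c$ such that $\widetilde B\triangle O$ is covered by countably many thin sets.*

*Proof.* The assertion holds for open sets. It is preserved by countable unions, using products of cocycles.

For complements, put $F=\mathcal G_c\setminus O$ and take $c',K$ from Lemma 5.2. Let $F'$ be the preimage of $F$ in $\mathcal G_{c'}$, and let $O'$ be its interior. It suffices to show that $F'\setminus O'$ is thin.

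Let $c''$ extend $c'$, and let $N\subseteq\mathcal G_{c''}$ be a nonempty open set mapping into $F'$. Choose a small portion $M$ of $G_{c''}$ inside $N$. Then choose a portion $L$ of $K$ with $s(L)\subseteq t(M)$, on which $c''$ varies so little that $MLL^{-1}\subseteq N$. By (F1),
$$M\,\overline{LL^{-1}}\subseteq F.$$

Take $V,\Omega$ as in (3), and choose $(x,y)\in M$ with $y\in V$. Suppose that $(x_n,y_n)\to(x,y)$ in the $c'$-topology. By (F1), there are $(x_n,y_n')\in M$ converging to $(x,y)$. Then $y_n,y_n'\to y$ and $c'(y_n',y_n)\to1$. By (3), $(x_n,y_n)\in F$ for large $n$.

Since $E$ is dense in $\mathcal G_{c'}$, we conclude that $(x,y)\in O'$. Thus $N$ does not map into $F'\setminus O'$. ∎

**Lemma 5.4.** *For nonempty open $U\subseteq Y$, the set $\widetilde E\cap(U^2\times\Gamma)$ is not covered by countably many thin sets.*

*Proof.* Suppose that thin sets $F_0\subseteq F_1\subseteq\cdots$ cover it. Take $c',K$ from Lemma 5.2, and discard so that $s(K)=Y$. Each $F_j\cap E$ is $c$-closed and nowhere dense in the $c'$-topology.

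A *realization* of a finite rooted tree assigns a point of $Y$ to each vertex and an element $k\in K$ to each edge, with $s(k)$ at the child and $t(k)$ at the parent. On the space of realizations, evaluation at any vertex is open, and cocycle values between vertices are continuous.

To *double* an edge is to attach to its parent a second copy of that edge and everything below it. A realization induces a realization of the doubled tree.

*Claim.* For any $j$, the induced realization is a limit of realizations in which no pair of leaves from opposite copies lies in $F_j$.

Write the original realization as $(a,k,b)$, where $a$ realizes the part below the edge and $b$ realizes the rest. Let $r(a)$ be the value at the root of $a$. Fix open neighbourhoods $A,L,B$ of these three components. Shrink $L$ so that each of its elements fits a member of $A$ below and a member of $B$ above. Take $V,\Omega$ from (3).

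Consider the nonempty space of pairs $(a,a')\in A^2$ whose roots are $E$-related points of $V$ with $c'$-value in $\Omega$. Topologize it using $a$, $a'$ and that value. By (F1), evaluation at a leaf of each copy is a continuous open map to $E$ with the $c'$-topology. Hence some $(a,a')$ has all cross pairs of leaves outside $F_j$, in both orders.

By (3), $(r(a),r(a'))$ is a $c$-limit of pairs $(s(k_n),s(k_n'))$ with $k_n,k_n'\in L$ and $t(k_n)=t(k_n')$. Lift these points to realizations $a_n\to a$ and $a_n'\to a'$. For large $n$, the cross pairs remain outside the $c$-closed set $F_j$. Complete the realization with a member of $B$. This proves the claim.

Let $\mathcal T_j$ be the tree whose vertices of height $m\le j$ are the $\sim_m$-classes in $2^j$. We obtain $\mathcal T_{j+1}$ by adding a new root and then doubling, one at a time, the edges from height $m_j$ to height $m_j+1$.

Start with a point of $U$ and realize these trees recursively, applying the claim for $F_j$ at each doubling. Choose the approximations so close that:

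- edge values converge uniformly in $K$;
- for pairs of leaves, the triples $(x,y,c(x,y))$ converge uniformly, with limits in $U^2\times\Gamma$;
- once a triple has been put outside $F_j$, all limits of its descendants stay outside $F_j$.

This is possible because each stage imposes finitely many open conditions.

Let $\phi(z)$ be the limit of the values at the leaves $z|j$. This continuous map comes with an infinite $K$-path from $\phi(z)$, whose vertex of height $m$ depends only on $(z_l)_{l\ge m}$. Thus $zE_1z'$ implies $\phi(z)E\phi(z')$.

If $z,z'$ are not $E_1$-related, their leaves lie in opposite copies of a doubled edge at infinitely many stages. To see this, consider for each $m$ the first differing bit $j$ with $m_j\ge m$. Their limit triple therefore belongs to $\mathcal G_c\setminus\bigcup_jF_j$, and so is not in $\widetilde E$. Hence $\phi$ reduces $E_1$ to $E$, a contradiction. ∎

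*Proof of Theorem 5.1.* Apply Lemma 5.3 to $E$, obtaining $c$ and $O\subseteq\mathcal G=\mathcal G_c$. Then $\widetilde E$ is comeager in $O$. By Lemma 5.4, the first projection of $O$ is dense.

Fix a compatible left-invariant metric on $\Gamma$. For each $n\ge1$, add to the given covers one on whose members $(y,u)\mapsto c(u,y)$ has range of diameter less than $1/n$.

Let $Y^*$ be the result of discarding. Let $\Gamma$ act on the second coordinate of $Y\times\Gamma$ by left multiplication. By (F2) for $G_c$, every $y\in Y^*$ satisfies
$$\mathcal G_y=\overline{\{(u,c(y,u)):u\in[y]_E\cap Y^*\}}.$$
Together with (F1) and symmetry, this gives
$$\mathcal G_x=\gamma\mathcal G_y\quad\text{whenever }x,y\in Y^*\text{ and }(x,y,\gamma)\in\mathcal G.\tag{5}$$

Fix one of the covers. The open sets in which some $\widetilde B$ is comeager have union dense in $O$. By Kuratowski–Ulam, we may therefore assume that every $y\in Y^*$ has an open neighbourhood $U$, an open set $N$ meeting $\mathcal G_y$, and a member $B$ of the cover, such that
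$$B_{y'}\times\Gamma\text{ is comeager in }\mathcal G_{y'}\cap N\quad\text{for every }y'\in U\cap Y^*.$$

Choose an open $N_0$ meeting $\mathcal G_y$ and a neighbourhood $\Omega$ of $1$ such that $N_0\subseteq\gamma N$ for all $\gamma\in\Omega$. By (F1), shrink $U$ so that $N_0$ meets $\mathcal G_{y'}$ for every $y'\in U\cap Y^*$. Then
$$y',y''\in U\cap Y^*,\quad\gamma\in\Omega,\quad(y',y'',\gamma)\in\mathcal G\quad\Longrightarrow\quad(y',y'')\in BB^{-1}.\tag{6}$$
Indeed, by (5), both $B_{y'}\times\Gamma$ and $B_{y''}\times\Gamma$ are comeager in $\mathcal G_{y'}\cap N_0$. This proves (b).

For (a), let $(x,y,\gamma)\in\mathcal G$ with $x,y\in Y^*$. Choose $y_n\in[x]_E\cap Y^*$ with $y_n\to y$ and $\gamma_n=c(x,y_n)\to\gamma$. By (5), $(y_n,y,\gamma_n^{-1}\gamma)\in\mathcal G$. Applying (6) to the added covers shows that $y_nEy$ eventually and that $c(y_n,y)\to1$. Hence $xEy$ and $c(x,y)=\gamma$. ∎

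## 6. Removing the meager set

We may assume that $E$ is a $\Delta^1_1$ relation on $X=2^\omega$. Everything in this section relativizes to any real.

A point $x$ is *low* if $\omega_1^x=\omega_1^{\mathrm{CK}}$. In a recursively presented space, the low points meet every nonempty $\Sigma^1_1$ set and form a Polish space in the topology generated by the $\Sigma^1_1$ sets. Recursive maps induce continuous open maps between these spaces. *Generic* will refer to these topologies. In particular, coordinates of generic tuples are generic, and generic points of a recursive image of a $\Sigma^1_1$ set have generic preimages in that set.

We use two consequences of boundedness.

**(G1)** A low point outside a $\Sigma^1_1$ set $A$ has a $\Delta^1_1$ neighbourhood disjoint from $A$.

**(G2)** A low sequence $(a_m)$ converging to $a$ in the topology generated by the $\Delta^1_1$ sets also converges to $a$ in the $\Sigma^1_1$ topology.

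For (G1), use an initial segment of the $\Pi^1_1$ rank on the complement of $A$. For (G2), suppose that $a\in A$ but infinitely many $a_m$ lie outside $A$. Some infinite set of these indices is $\Delta^1_1$ in the sequence. Their ranks are bounded below $\omega_1^{\mathrm{CK}}$, contradicting $\Delta^1_1$ convergence.

Apply Theorem 5.1 to the space of low points of $X$ and to all partitions of $E$ given by $\Delta^1_1$ maps $E\to\omega$. We obtain $Y^*$ and $c^*$. For a compatible left-invariant metric $d$, put $\rho^*(x,y)=d(1,c^*(x,y))$.

A symmetric Borel relation $R\subseteq E$ is *large* if there is a Borel map $k:E\to\omega$ such that
$$k(a,u)=k(b,u)\ \Longrightarrow\ aRb.$$
It is *effectively large* if $R$ and $k$ are $\Delta^1_1$. This is a $\Pi^1_1$ condition on their codes.

A *pattern* is a sequence of pairs from $E$. A relation *contains* the pattern if it contains all its pairs. A $\Sigma^1_1$ set of patterns is *wide* if, for some $\epsilon>0$, each generic member has a pair of $\rho^*$-distance greater than $\epsilon$.

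**Lemma 6.1.** *Let $A$ be wide.*

(a) *There is a $\Delta^1_1$ partition $(B_i)$ of $E$ such that no $B_iB_i^{-1}$ contains a pattern from $A$.*

(b) *For each $x\in Y^*$, there are a $\Delta^1_1$ set $V\ni x$ and an effectively large $R$ such that $R\cap V^2$ contains no pattern from $A$.*

*Proof.* (a) Call $B\subseteq E$ *free* if $BB^{-1}$ contains no pattern from $A$. This property is $\Pi^1_1$ on $\Sigma^1_1$. Suppose that the free $\Delta^1_1$ sets do not cover $E$. Their complement in $E$ is then a nonempty $\Sigma^1_1$ set. It has a nonempty $\Sigma^1_1$ subset $B$ on whose generic points $(y,u)\mapsto c^*(u,y)$ has range of diameter less than $\epsilon$.

By reflection, $B$ is not free. Choose generically a pattern $(a_n,b_n)_n\in A$ together with points $u_n$ satisfying $(a_n,u_n),(b_n,u_n)\in B$. Then $\rho^*(a_n,b_n)<\epsilon$ for every $n$, contradicting wideness. So the free $\Delta^1_1$ sets cover $E$, and $\Pi^1_1$ uniformization gives the partition.

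(b) By Theorem 5.1(b), there are $i$, a $\Sigma^1_1$ set $V\ni x$, and $\delta>0$ such that $B_iB_i^{-1}$ contains every related pair from $V\cap Y^*$ of distance at most $\delta$. Reflect $B_iB_i^{-1}$ to a symmetric $\Delta^1_1$ relation $Q\subseteq E$ containing no pattern from $A$.

The constant patterns from $(E\cap V^2)\setminus Q$ form a wide set. By (a), there is a $\Delta^1_1$ map $k$ such that $k(a,u)=k(b,u)$ implies $aQb$ for $a,b\in V$. Reflect $V$ to a $\Delta^1_1$ set with this property, and put $R=Q\cup(E\setminus V^2)$. ∎

**Lemma 6.2.** *Every large relation contains $\{\rho<1\}$ for some gauge $\rho$.*

*Proof.* By relativization, Lemma 2.2(b) and rescaling, it suffices to show that each effectively large $R$ contains $Q^3$ for some large $Q$.

Call $x$ *good* if there are a $\Delta^1_1$ set $V\ni x$ and an effectively large $Q$ with $(Q\cap V^2)^3\subseteq R$. The set of good points is $\Pi^1_1$.

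Let $x\in Y^*$. By Theorem 5.1(b), there are a $\Sigma^1_1$ set $V_0\ni x$ and $\epsilon>0$ such that $R$ contains every related pair from $V_0\cap Y^*$ of distance at most $3\epsilon$. The patterns
$$(a_0,a_1),\ (a_1,a_2),\ (a_2,a_3),\qquad(a_0,a_3)\in V_0^2\setminus R,$$
therefore form a wide set. Lemma 6.1(b) gives $V,Q$ with $(Q\cap V^2)^3\cap V_0^2\subseteq R$. Reflect $V_0$ and intersect it with $V$. This shows that $x$ is good.

Every nonempty $\Sigma^1_1$ set meets $Y^*$, so all points are good. Partition $X$ into countably many Borel sets $V_n$ with corresponding relations $Q_n$. Then $Q=\bigcup_n(Q_n\cap V_n^2)$ is as required. ∎

The classes need not admit a Borel choice of dense sequences. We deal with this by adding points.

**Lemma 6.3.** *Every gauge $\rho$ on $E$ has a representation (1) on all of $X$.*

*Proof.* Put $X_0=X$ and $X_{j+1}=X_j\sqcup(X\times\omega)$. Extend $E$ by putting each new point $(x,n)$ in the class of $x$. We successively extend $\rho_0=\rho$ to gauges $\rho_j$.

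Given $\rho_j$, put $\epsilon=2^{-j}$. By Lemma 2.1, there are sets $B_n(x)\subseteq X_j$, Borel uniformly in $x\in X$, which have diameter at most $\epsilon$ and cover the class of $x$. For $xEx'$, define
$$xQ_nx'\iff\rho_j(b,b')\le4\epsilon\text{ for all }b\in B_n(x),\ b'\in B_n(x').$$
This relation is coanalytic. Within a class, the points $x$ for which $B_n(x)$ meets a given $\epsilon$-ball form a clique. So do those for which $B_n(x)$ is empty. By Lemma 2.1 and separation, $Q_n$ contains a large relation. Choose a gauge $\rho_n'$ with $\{\rho_n'<1\}\subseteq Q_n$.

Let $d$ be the chain pseudometric, truncated at $1$, generated by the following links:

- pairs in $X_j$, with weight $\rho_j$;
- pairs $((x,n),(x',n))$, with weight $\rho_n'(x,x')$;
- pairs $((x,n),b)$ with $b\in B_n(x)$, with weight $2\epsilon$.

An excursion of weight less than $1$ that leaves $X_j$ at $b$ and first returns at $b'$ has weight at least $4\epsilon\ge\rho_j(b,b')$. Hence $d$ extends $\rho_j$. It is separable on classes, so Lemma 2.2(a) gives a gauge $\rho_{j+1}\le d$ extending $\rho_j$.

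In $\bigcup_jX_j$, the countably many points added over $x$ are dense in its class. Apply Lemma 2.3. ∎

**Lemma 6.4.** *Suppose that $y_m,x_{n,m}\in[x]_E$ and $x_n\in[y]_E$ satisfy:*

(i) *$x_n\to x$, and $(y_m,x_{n,m})\to(y,x_n)$ as $m\to\infty$ for each $n$, in the $\Delta^1_1$ topologies of $X$ and $X^2$;*

(ii) *for every effectively large $R$, we have $y_mRy_{m'}$ for all large $m,m'$, and $\forall^\infty n\,\forall^\infty m\ xRx_{n,m}$.*

*Then, for every effectively large $R_0$, we have $y_mR_0y$ for all large $m$. In particular, $xEy$.*

*Proof.* For fixed $R_0$, the counterexamples form a $\Sigma^1_1$ set. Suppose that it is nonempty.

We first show that a generic counterexample satisfies (ii) for each relation $\{\rho^*\le\epsilon\}$. Otherwise, for some $\epsilon$, one of the two clauses fails generically on a nonempty $\Sigma^1_1$ set $A_0$ of counterexamples. According to the clause, take all patterns
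$$(y_m,y_{m'})_{m,m'\ge N}\qquad\text{or}\qquad(x,x_{n,m})_{n\ge N,\ m\ge h(n)}$$
arising from members of $A_0$, with $N\in\omega$ and $h\in\omega^\omega$. They form a wide set. Fix a generic member of $A_0$, and apply Lemma 6.1(b) at its point $y$ or $x$, respectively. By (i) and (ii), the resulting $R\cap V^2$ contains one of these patterns, a contradiction.

Now fix a generic counterexample and put $h_m=c^*(x,y_m)$. The first clause shows that $(h_m)$ is Cauchy in the left uniformity. By (G2) and the continuity of $c^*$ on the generic points of $E$,
$$c^*(y_m,x_{n,m})\longrightarrow g_n:=c^*(y,x_n).$$
The second clause now shows that, for every neighbourhood $\Omega$ of $1$, there is $n$ with $h_mg_n\in\Omega$ for all large $m$. Thus $h_mh_{m'}^{-1}\in\Omega\Omega^{-1}$ eventually.

So $(h_m)$ is Cauchy in both uniformities, and converges. By Theorem 5.1(a), $xEy$ and the limit is $c^*(x,y)$. Hence $\rho^*(y_m,y)\to0$. Theorem 5.1(b), applied to a partition witnessing that $R_0$ is effectively large, gives $y_mR_0y$ eventually. This is a contradiction. ∎

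**Proposition 6.5.** *For every cocycle $c_0$ on $E$, there are a cocycle $c_1$ and a topology $\tau$ on $X$, generated by countably many Borel sets, with the following property. If $(x,y,\gamma_0,\gamma_1)$ lies in the closure of the graph of $(c_0,c_1)$, using $\tau$ on $X$, then $xEy$ and $\gamma_0=c_0(x,y)$.*

*Proof.* By relativizing, assume that $c_0$ is $\Delta^1_1$, as is a compatible left-invariant metric $d$ on its recursively presented group. The relations $\{d(1,c_0)<2^{-n}\}$ are then effectively large.

There are only countably many effectively large relations. By Lemma 6.2, there is one gauge $\rho$ such that each of them contains some $\{\rho<\epsilon\}$. Represent $\rho$ by $c_1,\iota$ using Lemma 6.3, and put $c=(c_0,c_1)$. Choose a real $p$ in which these objects are $\Delta^1_1$. Let $\tau$ be generated by the $\Delta^1_1(p)$ sets.

The counterexamples $(x,y,\gamma)$, where $\gamma=(\gamma_0,\gamma_1)$, form a $\Sigma^1_1(p)$ set. Suppose that it is nonempty, and choose a member that is low relative to $p$.

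For every $\Sigma^1_1(p)$ set $V\ni y$ and basic open $\Omega\ni\gamma$, there is $y'\in V\cap[x]_E$ with $c(x,y')\in\Omega$. Otherwise, (G1) gives a $\Delta^1_1(p)$ set $U\ni x$ such that the graph misses $U\times V\times\Omega$. Separation then lets us enlarge $V$ to a $\Delta^1_1(p)$ set with the same property, a contradiction.

We can therefore choose $y_m\in[x]_E$ converging to $y$ in the $\Sigma^1_1(p)$ topology, with $c(x,y_m)\to\gamma$. Symmetrically, choose $x_n\in[y]_E$ converging to $x$, with $c(y,x_n)\to\gamma^{-1}$.

The first projection of any $\Delta^1_1(p)$ subset of $E$ containing $(y,x_n)$ contains almost all $y_m$. Hence we can choose $x_{n,m}\in[x]_E$ with $(y_m,x_{n,m})\to(y,x_n)$ in the $\Delta^1_1(p)$ topology.

Since $c_1(x,y_m)\iota y_m\to\gamma_1\iota y$, the sequence $(y_m)$ is $\rho$-Cauchy. Also, by (1),
$$\lim_n\lim_m\rho(x,x_{n,m})=\lim_n d_{\mathbb U}\bigl(\iota x,\ \gamma_1c_1(y,x_n)\iota x_n\bigr)=0.$$
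Thus Lemma 6.4 applies. It gives $xEy$ and $c_0(y_m,y)\to1$. Consequently $c_0(x,y)=\gamma_0$, a contradiction. ∎

### Proof of Theorem A

Assume (1). Start with the trivial cocycle $c_0$, and apply Proposition 6.5 to each $c_n$ to obtain $c_{n+1}$. Give $X$ the topology generated by all the resulting topologies. The product cocycle $c=(c_n)_n:E\to\Gamma$ has closed graph.

Define an equivalence relation on $X\times\Gamma$ by
$$(x,g)\approx(y,h)\iff xEy\text{ and }h=g\,c(x,y).$$
It is closed, so its complement is a countable union of Borel rectangles. Applying invariant separation to the sides of each rectangle gives $\approx$-invariant Borel sets $A_n$ that separate its classes.

Let $\Phi_n(x)$ be the closed set of $g\in\Gamma$ such that $(A_n)_x$ is nonmeager in every neighbourhood of $g$. It differs from $(A_n)_x$ by a meager set. The map
$$\Phi=(\Phi_n)_n:X\to F(\Gamma)^\omega$$
is Borel, where $F(\Gamma)$ is the Effros space of closed sets. Right translation gives a Borel action of $\Gamma$ on the target.

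If $xEy$, then $\Phi(y)=\Phi(x)c(x,y)$. Conversely, suppose that $\Phi(y)=\Phi(x)\gamma$. For comeager many $g$, the points $(x,g)$ and $(y,g\gamma)$ belong to the same sets $A_n$. Hence $xEy$ and $\gamma=c(x,y)$.

Thus $\Phi$ is a reduction. Taking $x=y$ shows that every $\Phi(x)$ has trivial stabilizer. The saturation of $\Phi(X)$ is analytic and the free part of the action is coanalytic, so an invariant Borel set lies between them. Restricting the action to that set proves (3). ∎
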